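\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\renewcommand{\thelem}{S\arabic{lem}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\lt}{lt}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\title{Identification by anchoring in fixed-effects models for binary outcomes: a classification of link functions and a six-period threshold for the probit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Repeated binary outcomes are commonly analyzed with a known link function and an unrestricted effect for each unit. With two periods and bounded regressors, Chamberlain showed that only the logistic link identifies the regression coefficients. Certain generalized logistic links are known to permit identification with more periods, and it was left open whether any others do. In this paper, we classify the links that permit identification with finitely many periods, among those that are analytic and bounded in a strip. Our starting point is the anchoring of treatment comparisons on a common comparator, as used to combine trials with external data. Exact anchoring removes the unit effect if and only if the inverse link is a quasi-abelian function. With continuous regressors, these are also exactly the links that yield positive semiparametric information. Anchoring on nearly identical treatments shows that point identification can be achieved if and only if the inverse link satisfies an autonomous polynomial differential equation that is not preserved by rescaling. In particular, when bounded regressors vary continuously around a constant path, the fixed-effects probit model is point identified if and only if there are at least six periods, although its information is zero for every number of periods.
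\end{abstract}

\section{INTRODUCTION}

Many studies record a few binary outcomes in each of a large number of units, such as persons, matched sets, or clinical centers. Each unit has its own baseline risk, which may be related to the treatments it receives and cannot be estimated consistently \cite{neyman}. The standard model sets the risk in period $t=1,\dots,T$ equal to $F(\alpha+X_t'\beta)$, where $F$ is a known distribution function and $\alpha$ is the unit effect. When $F$ is logistic, conditioning removes $\alpha$ \cite{rasch,andersen}. For other choices of $F$, sign comparisons can recover the direction of $\beta$, but say nothing about its length \cite{manski}.

Chamberlain \cite{chamberlain} studied $T=2$ with a period effect. He proved that, unless $F$ is logistic, the information for the coefficients is zero and bounded regressors lead to a failure of identification, on open sets of parameter values. Davezies, D'Haultf{\oe}uille, and Mugnier \cite{ddm}, building on Johnson \cite{johnson}, showed that the conclusion changes for $T\geq3$. They obtained moment restrictions and identification results for ``generalized logistic'' distributions, whose odds or reciprocal odds are finite sums of exponentials. They left open whether this is the only family for which point identification can be achieved. Functional differencing \cite{bonhomme} finds moment restrictions in a given model, but does not say which models have them. For the probit model with fixed $T$, attention has turned to bounds \cite{cfhn} and approximate restrictions \cite{dhaene}.

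Here, we answer the open question using an idea from the work of Ung and colleagues on combining a trial with external data \cite{ung}. They observe that an unknown effect of study participation is harmless if it does not interact with treatment on a given scale, because a comparator shared between studies can then cancel it. They carry this out on the difference and ratio scales. We regard each unit as a small study and $F$ as the scale, allow several comparators, and determine all smooth scales on which the cancellation works, either exactly or in a limit. The first class governs information and the second governs identification. Both are larger than the generalized logistic family. The normal distribution belongs only to the second, and we find the exact number of periods it requires. To our knowledge, the two classifications and this threshold are new.

\section{SETUP AND DATA}

\subsection{Sampling scheme}
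We observe independent copies of $(X,Y)$, one per unit, with $T$ fixed. The $T\times p$ matrix $X$ has rows $X_t'$ containing the treatments and covariates in period $t$, and $Y\in\{0,1\}^T$. The unit effect $\alpha\in\R$ is not observed. Its conditional law given $X=x$ is $\pi_x$.

\subsection{Notation}
We call $\eta=X\beta\in\R^T$ the \emph{index vector}. For $S\subseteq\{1,\dots,T\}$, let
\[
Y_S=\prod_{t\in S}Y_t,\qquad f_S(\alpha;\eta)=\prod_{t\in S}F(\alpha+\eta_t),
\]
with empty products equal to one. Let $f(\alpha;\eta)\in\R^{2^T}$ be the vector of all the $f_S$. Every function of $Y$ is a unique linear combination of the $Y_S$. The standard normal distribution function and density are $\Phi$ and $\varphi$.

\section{ESTIMANDS}

The estimand is $\beta$. When the model is causal, $(x-\tilde x)'\beta$ is the effect of treatment $x$ versus $\tilde x$ on the scale $F^{-1}$, in every unit. A value $\tilde\beta$ is \emph{compatible} with the data if, together with some conditional law $\tilde\pi_x$ of the unit effect, it generates the true law of $(X,Y)$. No restriction is placed on $\tilde\pi_x$. We say that $\beta$ is \emph{identified} if no other value is compatible.

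Let $\dot\ell(X,Y)$ be the score for $\beta$ with $\pi$ held fixed. The semiparametric \emph{information} in direction $b\in\R^p$ is
\[
I(b)=\inf_h\E\Big[\big\{b'\dot\ell-\E[h(\alpha,X)\mid X,Y]\big\}^2\Big],
\]
where $h$ ranges over bounded functions with $\E[h\mid X]=0$. The subtracted terms are the scores of the submodels $(1+sh)\,d\pi_x$.

\section{CORE IDENTIFIABILITY CONDITIONS}

\subsection{Conditions on the model and the regressors}

\noindent(A1) \textit{No interaction between unit and treatment on the scale $F$.} Given $(X,\alpha)$, the $Y_t$ are independent and $\Pr[Y_t=1\mid X,\alpha]=F(\alpha+\eta_t)$. Thus $\E[Y_S\mid X,\alpha]=f_S(\alpha;\eta)$.

\medskip\noindent(A2) \textit{Smoothness of the scale.} The distribution function $F$ extends to a bounded holomorphic function on some strip $|\operatorname{Im}z|<\delta$. It follows that $F$ is strictly increasing and that each of its derivatives is bounded on $\R$. The logistic, generalized logistic, normal, extreme value, and Student distributions all qualify.

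\medskip\noindent(A3) \textit{Bounded regressors.} The support of $X$ is bounded.

\medskip\noindent(A4) \textit{Dispersed unit effects.} There are a bounded open interval $J\neq\emptyset$ and a constant $\kappa>0$ such that the true $\pi_x$ is at least $\kappa$ times Lebesgue measure on $J$, for almost every $x$.

\medskip\noindent(A5) \textit{Nearly constant treatment paths.} The matrix $X$ has a Lebesgue density, and its support contains a neighborhood of a matrix whose rows all equal some $x^0\in\R^p$.

\subsection{Reasoning about the conditions}

Conditions A1 through A4 are assumed throughout, and A5 only where stated. Condition A4 concerns the true law alone. It excludes cases, such as a degenerate unit effect, in which inequality constraints could determine $\beta$. We do not assume that $\pi_x$ is continuous in $x$. Condition A5 holds, for example, if $X$ is uniform on a cube $[0,1]^{T\times p}$. Our negative results on identification do not use A5, so they cover discrete regressors and period indicators too.

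\section{IDENTIFICATION}

We first determine when the unit effect can be cancelled exactly, then when it can be cancelled in a limit, and finally treat the probit model. All proofs are in the Supplement that follows the references.

\subsection{Exact anchoring}

Suppose that the outcome mean is $F(x+y)$, where $x$ is the effect of a study relative to an external source and $y$ is the effect of a treatment relative to a shared control. Within covariate strata, the anchored formulas of \cite{ung} then read
\[
F(x+y)=F(y)+\{F(x)-F(0)\}\qquad\text{and}\qquad F(x+y)=F(x)\,\frac{F(y)}{F(0)},
\]
for $F(x)=x$ and $F(x)=e^x$, respectively. We extend them by allowing several anchors.

\paragraph{Identifiability conditions}
We say that $F$ has an \emph{anchoring formula} if there are real numbers $a_1,\dots,a_n$ and polynomials $A,B$ such that, with $\xi(x)=(F(x+a_1),\dots,F(x+a_n))$,
\begin{equation}\label{anchor}
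F(x+y)=\frac{A(\xi(x),\xi(y))}{B(\xi(x),\xi(y))},\qquad B(\xi(x),\xi(y))\not\equiv0 .
\end{equation}
We call $F$ \emph{quasi-abelian} if $F=r\circ\gamma$, where $G$ is a connected commutative complex algebraic group, $\gamma:\C\to G$ is a holomorphic homomorphism with Zariski dense image, and $r$ is a rational function on $G$. When $G$ is linear, these are the rational functions of $x,e^{\lambda_1x},\dots,e^{\lambda_kx}$. Other groups contribute elliptic functions and their higher-dimensional analogues.

A \emph{restriction at $\eta$} is a nonzero vector $v$ with $v\cdot f(\alpha;\eta)=0$ for all $\alpha$. Equivalently, $\sum_Sv_SY_S$ has conditional mean zero whatever the unit effect.

\paragraph{Identification}
\begin{prop}\label{p1}
The following statements are equivalent.
\begin{enumerate}
\item[(a)] For some $T$, restrictions exist on a set of $\eta\in\R^T$ of positive Lebesgue measure.
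\item[(b)] $F$ has an anchoring formula.
\item[(c)] $F$ is quasi-abelian.
\end{enumerate}
When they hold, restrictions exist at every $\eta$ for all sufficiently large $T$.
\end{prop}

For example, every finite mixture of logistic distributions is quasi-abelian. The equal mixture of two standard logistic laws centered at $\pm a\ne0$ is
\[
F(x)=\frac{u(u+k)}{u^2+2ku+1},\qquad u=e^x,\quad k=\cosh a .
\]
Its odds, $u(u+k)/(1+ku)$, have both zeros and poles in the complex $x$-plane, so it is not generalized logistic. For $T=3$, the eight functions $f_S$ have a common denominator and numerators of degree at most six in $e^\alpha$. A restriction therefore exists with only three periods.

Outside the quasi-abelian class, Chamberlain's conclusion for models with period effects holds for every $T$.

\begin{prop}\label{p2}
Suppose that $F$ is not quasi-abelian, $T\ge2$, and the regressors include indicators of periods $2,\dots,T$. Write $\beta=(\tau,\beta^*)$, where $\tau$ contains the period effects. For almost every $\tau^0\in\R^{T-1}$, identification fails at every $\beta$ in a neighborhood of $(\tau^0,0)$.
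\end{prop}

\subsection{Anchoring on nearly identical treatments}

Under A5, some units receive nearly the same treatment in all periods. Such ``near stayers'' are known to be informative about derivatives and average effects \cite{graham,hoderlein}. We use them differently. Repeated differences within a unit estimate $F'(\alpha),F''(\alpha),\dots$, and differences from disjoint sets of periods can be multiplied. A differential equation for $F$ can then take the place of \eqref{anchor}.

\paragraph{Identifiability conditions}
We call $F$ \emph{scale-detecting} if it satisfies an equation $P(F,F',\dots,F^{(m)})=0$, with $P$ a polynomial with constant real coefficients, that $x\mapsto F(cx)$ fails to satisfy for some $c>0$.

\paragraph{Identification}
\begin{prop}\label{p3}
\leavevmode
\begin{enumerate}
\item[(a)] If $F$ is scale-detecting, there is a $T_0$, depending only on $F$, such that under A5 every $\beta$ is identified whenever $T\ge T_0$.
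\item[(b)] If $F$ is not scale-detecting, then for every $T$ and every bounded design there is an $\varepsilon>0$ such that no $\beta$ with $0<|\beta|<\varepsilon$ is identified. For each such $\beta$, the value $c\beta$ is compatible with the data for all $c$ near one.
\end{enumerate}
\end{prop}

Thus, some bounded design with finitely many periods identifies every $\beta$ if and only if $F$ is scale-detecting. This answers the question in \cite{ddm} for links satisfying A2.

\subsection{The probit model}

The normal distribution is scale-detecting, because
\begin{equation}\label{normal}
(\Phi'')^2-\Phi'\Phi'''=(\Phi')^2 ,
\end{equation}
and rescaling by $c$ multiplies the left side by $c^4$ and the right side by $c^2$. Estimating either product on the left takes six periods. It turns out that no other strategy can use fewer.

\begin{prop}\label{p4}
Let $F=\Phi$.
\begin{enumerate}
\item[(a)] If $T\geq6$ and A5 holds, every $\beta$ is identified.
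\item[(b)] If $T\le5$, then for every bounded design and every $\beta\neq0$, the value $c\beta$ is compatible with the data for all $c$ near one.
\item[(c)] For every $T$, there is no restriction at any $\eta$ with distinct coordinates. In particular, $\Phi$ is not quasi-abelian.
\end{enumerate}
\end{prop}

By parts (a) and (c), six periods identify the probit coefficients even though, at almost every value of $X$, the model implies no moment equality free of the unit effect.

\section{ESTIMATION AND INFERENCE}

The two forms of anchoring have different consequences for estimation.

\begin{prop}\label{p5}
Suppose that A5 holds and $\beta\ne0$.
\begin{enumerate}
\item[(a)] If $F$ is not quasi-abelian, then $I(b)=0$ for every $b$ and every $T$.
\item[(b)] If $F$ is quasi-abelian, there is a $T_1$, depending only on $F$, such that $I(b)>0$ for every $b\neq0$ whenever $T\geq T_1$. Moreover, $F$ is scale-detecting.
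\end{enumerate}
\end{prop}

In case (a), no regular estimator converges at the parametric rate \cite{chamberlain86}. In case (b), the proof constructs bounded estimating functions with nonzero expected derivative in any given direction. Every link satisfying A2 therefore falls in exactly one row of Table \ref{tab}. The examples are verified in Section \ref{examples}.

\begin{table}[ht]
\centering\small
\caption{What finitely many periods can achieve under A1 through A5.}\label{tab}
\begin{tabular}{p{3.5cm}ccp{5.6cm}}
\toprule
Class of $F$ & All $\beta$ identified & Information & Examples\\
\midrule
Quasi-abelian & Yes & Positive & Logistic, generalized logistic, finite logistic mixtures\\
Scale-detecting, not quasi-abelian & Yes & Zero & Normal, extreme value, Student (including Cauchy)\\
Not scale-detecting & No & Zero & Odds equal to certain infinite sums of exponentials\\
\bottomrule
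\end{tabular}
\end{table}

\section{DISCUSSION}

In this paper, we used anchoring on shared comparators to characterize the smooth links for which a fixed-effects binary outcome model can be identified with bounded regressors, and those for which it has positive information. The generalized logistic family exhausts neither class. With two periods, identification and positive information single out the same link \cite{chamberlain}. With more periods they separate, and the probit model lies between them.

The positive probit result should be applied with care. It relies on units whose treatments barely change, and on high-order differences that amplify both sampling error and errors in $F$. By Proposition \ref{p2}, period effects can remove it.

Some questions remain. Our classification assumes A2, so it does not cover piecewise analytic links such as the Laplace. We have not found the smallest sufficient $T$ for a general link, or the best rate of estimation in the second row of Table \ref{tab}. We also do not claim a converse to Proposition \ref{p2}, that is, identification for every quasi-abelian link under arbitrary period effects.

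\clearpage
\section*{SUPPLEMENT}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{S\arabic{subsection}}

Analytic functions on $\R$ that are linearly independent remain so on every interval. Hence a restriction exists at $\eta$ if and only if the Gram matrix
\[
\Gamma_T(\eta)=\int_0^1f(\alpha;\eta)f(\alpha;\eta)^{\top}d\alpha
\]
is singular. Its determinant is analytic in $\eta$. For each $T$, restrictions therefore exist either everywhere or only on a closed null set.

\subsection{Proof of Proposition \ref{p1}}\label{s1}

The connection between addition formulas and abelian functions goes back to Weierstrass and Painlev\'e \cite{painleve}. We use Weil's theorem \cite{weil} in the following form. Let $W$ be an irreducible complex variety and $\mu:W\times W\dashrightarrow W$ an associative rational map. Suppose that $(z,z')\mapsto(z,\mu(z,z'))$ and $(z,z')\mapsto(\mu(z,z'),z')$ are birational. Then a birational map from $W$ to a connected algebraic group carries $\mu$ to the group law.

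\medskip\noindent\emph{(a) implies (b).} Let $m$ be the least $T$ with $\det\Gamma_T\equiv0$. Then $m\geq2$, since $F$ is not constant. Choose $a\in\R^{m-1}$ such that the functions $u_S=f_S(\cdot\,;a)$, $S\subseteq\{1,\dots,m-1\}$, are linearly independent. Let $\mathcal R$ be the real algebra generated by the functions $y\mapsto F(x+y)$, $x\in\R$. It is an integral domain, by analyticity. Consider the linear system over $\mathcal R$
\[
\sum_Su_S(x)\{A_S(y)-F(x+y)B_S(y)\}=0,\qquad x\in\R,
\]
with one equation for each $x$ and $2^m$ unknowns $A_S,B_S$. For each fixed $y$ it has a nonzero real solution, because a restriction exists at $(a,y)$. All minors of order $2^m$ thus vanish in $\mathcal R$, and the system has a nonzero solution in $\mathcal R$. Independence of the $u_S$ shows first that some $B_S$ is nonzero, and then that $\sum_Su_S(x)B_S(y)\not\equiv0$. The solution involves finitely many translates of $F$, so it gives \eqref{anchor}.

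\medskip\noindent\emph{(b) implies (c).} Let $K$ be the field generated over $\C$ by the components of $\xi$. For $y$ outside a discrete set, the denominator of \eqref{anchor} is not identically zero in $x$, so $F(\cdot+y)\in K$. Translation by $y$ therefore maps $K$ into itself for all $y$ outside a countable set. Every real number is a sum of two such $y$. Hence all real translations are automorphisms of $K$, and $F\in K$.

Let $W$ be the Zariski closure of $\xi(\R)$ in $\C^n$. It is irreducible, with function field $K$. Applying \eqref{anchor} at $(x+a_i,y)$ for each $i$ gives a rational map $\mu:W\times W\dashrightarrow W$ with
\[
\mu(\xi(x),\xi(y))=\xi(x+y)
\]
for generic $(x,y)$. By analyticity, the image under $\xi\times\dots\times\xi$ of any nonempty open subset of $\R^k$ is Zariski dense in $W^k$. It follows that $\mu$ is commutative and associative, and that $(z,z')\mapsto(z,\mu(z,z'))$ is dominant.

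Let $e$ be the degree of this last map. For $z$ in a dense Zariski open set, $\mu(z,\cdot)$ also has degree $e$. That set contains $\xi(x)$ for generic $x$, and $\mu(\xi(x),\cdot)$ is birational because it induces translation by $x$ on $K$. So $e=1$. By commutativity, the other map in Weil's theorem is birational too.

We obtain a connected commutative group $G$ with function field $K$. The curve $\xi$ becomes an analytic map $\gamma$ into $G$, defined off a closed discrete subset of $\R$, with $\gamma(x+y)=\gamma(x)+\gamma(y)$ wherever all terms are defined. Differentiation in $x$ shows that the velocity of $\gamma$, translated to the identity, is a constant $\omega$. The map $\gamma(x)-\exp(x\omega)$ is then additive and locally constant. It vanishes for small $x$, and hence, by taking small steps, wherever it is defined. So $\gamma$ extends to the homomorphism $x\mapsto\exp(x\omega)$ on $\C$, whose image is Zariski dense. Finally, $F\in K$ means that $F=r\circ\gamma$ for a rational function $r$.

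\medskip\noindent\emph{(c) implies (a).} We count dimensions, as is done for logit models in \cite{dobronyi,dano}. Since $r(g+h)$ is rational on $G\times G$, it equals
\[
\sum_{i=1}^qu_i(g)A_i(h)\Big/\sum_{i=1}^qu_i(g)B_i(h)
\]
for rational functions $u_i,A_i,B_i$, with the $u_i$ linearly independent. Thus, for $y$ outside a discrete set, $F(\cdot+y)$ is a ratio of two elements of $V=\operatorname{span}\{u_i\circ\gamma\}$. For almost every $\eta$, multiplication by the product of the $T$ denominators turns each $f_S$ into a product of $T$ elements of $V$. Such products span a space of dimension at most $\binom{T+q-1}{q-1}$, which is less than $2^T$ for all large $T$. The $f_S$ are then dependent over $\C$ and, being real, over $\R$. So $\det\Gamma_T\equiv0$, which also proves the last assertion. \qed

\subsection{A matching lemma and proof of Proposition \ref{p2}}

The next lemma adapts the convexity argument of \cite{chamberlain} so that it holds uniformly near ties in $\eta$. Call $\eta^0\in\R^T$ \emph{flexible} if, for $\eta$ in a neighborhood of $\eta^0$ and all real $\alpha$,
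\begin{equation}\label{decomp}
f(\alpha;\eta)=\sum_{k=1}^Ng_k(\eta)\,b_k(\alpha;\eta),
\end{equation}
where
\begin{enumerate}
\item[(i)] $g_k$ is a vector of homogeneous polynomials of a common degree $w_k$;
\item[(ii)] $b_k(\cdot\,;\eta)$ is a bounded real analytic function that depends continuously on $\eta$ in the supremum norm;
\item[(iii)] $b_1(\cdot\,;\eta^0),\dots,b_N(\cdot\,;\eta^0)$ are linearly independent.
\end{enumerate}
The flexible points form an open set, by continuity of the Gram matrix of the $b_k$.

\begin{lem}\label{match}
If every point in the support of $X\beta$ is flexible, then $c\beta$ is compatible with the data for all $c$ near one.
\end{lem}

\begin{proof}
Cover the support by finitely many closed balls, each having a neighborhood on which \eqref{decomp} holds with independent $b_k$. Assign each $x$ to the first ball containing $\eta=x\beta$. Let $H(\eta)$ be the Gram matrix of the corresponding $b_k(\cdot\,;\eta)$ in $L^2(J)$. Define
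\[
d_k=\int\{c^{-w_k}b_k(\alpha;\eta)-b_k(\alpha;c\eta)\}\,d\pi_x(\alpha),\qquad u=H(c\eta)^{-1}d,
\]
\[
d\tilde\pi_x(\alpha)=d\pi_x(\alpha)+1_J(\alpha)\sum_ku_kb_k(\alpha;c\eta)\,d\alpha .
\]
This construction is measurable in $x$. As $c\to1$, the vector $d$ tends to zero and $H(c\eta)^{-1}$ stays bounded, uniformly in $x$. By A4, $\tilde\pi_x$ is therefore nonnegative for almost every $x$ once $c$ is near one. By construction,
\[
\int b_k(\alpha;c\eta)\,d\tilde\pi_x=c^{-w_k}\int b_k(\alpha;\eta)\,d\pi_x .
\]
Since $g_k(c\eta)=c^{w_k}g_k(\eta)$, it follows that $\int f(\alpha;c\eta)\,d\tilde\pi_x=\int f(\alpha;\eta)\,d\pi_x$. The coordinate $S=\emptyset$ shows that $\tilde\pi_x$ has mass one. The remaining coordinates show that the two laws of $Y$ given $X=x$ agree.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p2}]
A point with no restriction is flexible: take the $b_k$ to be the $f_S$ and the $g_k$ to be the unit vectors. By Proposition \ref{p1}, such points form an open set of full measure. This set is invariant under adding a constant to all coordinates, so it contains $(0,\tau^0)$ for almost every $\tau^0\neq0$. By A3, it contains the support of $X\beta$ for all $\beta$ near $(\tau^0,0)$. Lemma \ref{match} applies.
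\end{proof}

\subsection{Proof of Proposition \ref{p3}}

Give the monomial $z_{j_1}\cdots z_{j_d}$ the \emph{weight} $j_1+\dots+j_d$. For a polynomial $P(z_0,z_1,\dots)$, write
\[
P_c=P(F,cF',c^2F'',\dots).
\]
Then $F(c\,\cdot)$ satisfies the equation defined by $P$ exactly when $P_c\equiv0$. Let $\mathcal W_w$ be the space of functions $P_1$ obtained from polynomials whose monomials all have weight $w$.

\begin{lem}\label{direct}
$F$ is scale-detecting if and only if the sum of the spaces $\mathcal W_w$ is not direct. In that case, there is a single $P$ with $P_1\equiv0$ and $P_c\not\equiv0$ for every positive $c\ne1$.
\end{lem}

\begin{proof}
Any $P$ gives $P_c=\sum_wc^wp_w$ with $p_w\in\mathcal W_w$. If the sum is direct, $P_1\equiv0$ forces every $p_w$, and hence every $P_c$, to vanish. Otherwise, choose a relation $\sum_wp_w=0$ among nonzero elements of distinct spaces $\mathcal W_w$, with as few terms as possible. It has at least two terms. By minimality, it is the only linear relation among these $p_w$, up to a factor. Hence $\sum_wc^wp_w\not\equiv0$ for positive $c\ne1$.
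\end{proof}

\begin{proof}[Proof of part (a)]
Let $\tilde\beta$ be compatible with the data. Following \cite{manski}, the sign of $\E[Y_2-Y_1\mid X]$ equals the sign of $(X_2-X_1)'\beta$, and also that of $(X_2-X_1)'\tilde\beta$. The support of $X_2-X_1$ contains a ball around zero. So either $\beta=\tilde\beta=0$, or $\beta\neq0$ and $\tilde\beta=c\beta$ for some $c>0$. We consider the second case.

Put $\eta=X\beta$ and $\eta_*=(x^0)'\beta$. Let $U_\varepsilon$ be the event that the $\eta_t$ are distinct and all within $\varepsilon$ of $\eta_*$. By A5, it has positive probability for every $\varepsilon>0$. For a set $B$ of $j+1$ periods, define
\[
D_B=j!\sum_{t\in B}\frac{Y_t}{\prod_{s\in B\setminus\{t\}}(\eta_t-\eta_s)} .
\]
Under the coefficient $c\beta$, the mean of $D_B$ given $(X,\alpha)$ is $j!$ times a divided difference of $z\mapsto F(\alpha+cz)$. By the mean value theorem for divided differences and A2, on $U_\varepsilon$ this mean is $c^jF^{(j)}(\alpha+c\eta_*)+O(\varepsilon)$, uniformly in $\alpha$ and $X$.

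Given a polynomial $Q$, form $\widehat Q$ by replacing each monomial $z_{j_1}\cdots z_{j_d}$ with $D_{B_1}\cdots D_{B_d}$, where the $B_i$ are disjoint and $|B_i|=j_i+1$. Different monomials may reuse periods. This is possible if $T$ is at least the largest value of degree plus weight among the monomials. Conditional independence gives, on $U_\varepsilon$,
\begin{equation}\label{limit}
\E[\widehat Q\mid X]=\int Q_c(\alpha+c\eta_*)\,d\tilde\pi_X+O(\varepsilon)
=\int Q_1(\alpha+\eta_*)\,d\pi_X+O(\varepsilon)
\end{equation}
almost surely. The two expressions come from the competing and the true model, respectively.

Take $P$ from Lemma \ref{direct} and $Q(z)=P(z_0,z_1/c,z_2/c^2,\dots)^2$. The number of periods required does not depend on $c$. Now $Q_c\equiv0$ and $Q_1=P_{1/c}^2$. So \eqref{limit} and A4 give
\[
\kappa\int_JP_{1/c}(\alpha+\eta_*)^2\,d\alpha=O(\varepsilon).
\]
Letting $\varepsilon\to0$ shows that $P_{1/c}\equiv0$, and hence $c=1$.
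\end{proof}

\begin{proof}[Proof of part (b)]
By Lemma \ref{match}, A3, and openness, it suffices to show that $\eta^0=0$ is flexible. Expand $f(\alpha;\eta)=\sum_wf^{[w]}(\alpha;\eta)$ into terms homogeneous of degree $w$ in $\eta$. As functions of $\alpha$, the coefficients of $f^{[w]}$ belong to $\mathcal W_w$.

Let $M\subseteq\R[\eta]^{2^T}$ be the graded module generated by all $f^{[w]}(\alpha;\cdot)$, for $w\geq0$ and $\alpha\in\R$. It is finitely generated by Hilbert's basis theorem. Choose minimal homogeneous generators $g_1,\dots,g_N$, of degrees $w_k$. Writing $\mathfrak m=(\eta_1,\dots,\eta_T)$, the generators of degree $w$ give a basis of $M_w/(\mathfrak mM)_w$.

We need to divide by the $g_k$ with a bound that does not depend on the degree, and use the standard norm argument for convergent division. Take a finite homogeneous Gr\"obner basis $\{G_i\}$ of $M$, ordering monomials $\eta^ae_S$ first by position $S$ and then lexicographically \cite[Chapter 15]{eisenbud}. Assign the size $\sigma_S\prod_tr_t^{a_t}$ to $\eta^ae_S$, and let $\|\cdot\|$ be the resulting weighted $\ell^1$ norm. For scalar polynomials, omit $\sigma_S$. If the positive numbers $\sigma_S$ and $r_t$ are separated widely enough, the leading terms satisfy
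\[
\|G_i-\lt G_i\|\le\tfrac12\|\lt G_i\|\qquad\text{for all }i.
\]
A division step that subtracts $uG_i$, where $u$ is a single term, lowers the norm of the remainder by at least $\frac12\|u\|\|\lt G_i\|$. The quotients therefore have norm at most a constant times that of the dividend. If we fix the divisor used for each monomial, they also depend linearly on the dividend. Expressing the $G_i$ through the $g_k$, we obtain
\[
f^{[w]}(\alpha;\cdot)=\sum_kg_k\,b_{k,w}(\alpha;\cdot),\qquad
\|b_{k,w}(\alpha;\cdot)\|\le C\|f^{[w]}(\alpha;\cdot)\| .
\]
Here $C$ does not depend on $w$ or $\alpha$. The polynomial $b_{k,w}$ is homogeneous of degree $w-w_k$ (zero if $w<w_k$), and its coefficients lie in $\mathcal W_w$. The same division applies to complex $\alpha$. Cauchy's estimates give $\|f^{[w]}(\alpha;\cdot)\|\le C_1^{w+1}$ throughout a narrower strip. So $b_k=\sum_wb_{k,w}$ converges uniformly for $\alpha$ in that strip and $\eta$ near zero. This proves \eqref{decomp} with (i) and (ii).

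The functions $b_k(\alpha;0)$ with $w_k=w$ are the coordinates of $f^{[w]}(\alpha;\cdot)$ in $M_w/(\mathfrak mM)_w$. As $\alpha$ varies, these classes span that quotient, by the definition of $M$. The coordinate functions are therefore linearly independent elements of $\mathcal W_w$. The sum of the $\mathcal W_w$ is direct by Lemma \ref{direct}, so (iii) holds.
\end{proof}

\subsection{Proof of Proposition \ref{p4}}

\begin{proof}[Proof of part (a)]
As before, we need only consider $\tilde\beta=c\beta$ with $c>0$ and $\beta\ne0$. Apply \eqref{limit} to $Q=z_2^2-z_1z_3-c^2z_1^2$. Its monomials require $3+3$, $2+4$, and $2+2$ periods. By \eqref{normal}, $Q_c\equiv0$ and $Q_1=(1-c^2)\varphi^2$. By A4, $\int\varphi(\alpha+\eta_*)^2d\pi_X$ is bounded away from zero. Letting $\varepsilon\to0$ gives $c=1$.
\end{proof}

Part (c) follows from the next lemma and Proposition \ref{p1}.

\begin{lem}\label{indep}
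If $a_1,\dots,a_r$ are distinct real numbers and $r\geq2$, the functions
\[
\alpha,\quad\varphi(\alpha+a_1),\quad\varphi(\alpha+a_2),\quad\Phi(\alpha+a_1),\dots,\Phi(\alpha+a_r)
\]
are algebraically independent over $\C$.
\end{lem}

\begin{proof}
Let $\lambda_1,\dots,\lambda_s$ be a basis of the additive group generated by the $a_i$. Put $\theta_0=e^{-\alpha^2/2}$, $\theta_j=e^{\lambda_j\alpha}$, and $L=\C(\alpha,\theta_0,\dots,\theta_s)$. These generators are algebraically independent, because distinct monomials in them have different growth at $+\infty$. The same reasoning applies to the first three functions in the statement, which lie in $L$. It remains to show that the $\Phi(\alpha+a_i)$ are algebraically independent over $L$.

The Kolchin--Ostrowski theorem \cite{kolchin} concerns antiderivatives of elements of a differential field of characteristic zero, taken in an extension with the same constants. It states that, if they are algebraically dependent over the field, then a nontrivial linear combination of them with constant coefficients lies in the field.

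Suppose, then, that $y=\sum_iu_i\Phi(\alpha+a_i)\in L$ with some $u_i\neq0$. Multiplying the $\theta_j$ by nonzero constants defines automorphisms of $L$ that commute with differentiation. They act on the functions $\varphi(\alpha+a_i)$ through distinct characters. Distinct characters are linearly independent, so some linear combination of images of $y$ has derivative $\varphi(\alpha+a_i)$. This contradicts Liouville's theorem that $\varphi$ has no elementary antiderivative \cite{rosenlicht}.
\end{proof}

\begin{proof}[Proof of part (b)]
By Lemma \ref{match}, it suffices to show that every $\eta^0\in\R^T$ is flexible when $T\le5$.

\medskip\noindent\emph{Step 1: a decomposition for $n$ periods.} We use determinants related to the Wronskians of \cite{reinhart}. For functions $h_1,\dots,h_n$ of $z$, let
\[
[h_1,\dots,h_n]=\frac{\det(h_j(\eta_t))_{t,j}}{\prod_{s<t}(\eta_t-\eta_s)} .
\]
This is the determinant of the divided differences of orders $0,\dots,n-1$, and so it extends to tied nodes. For $B=\{b_1<\dots<b_d\}\subseteq\{0,\dots,n-1\}$, put
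\[
\Delta_B(\alpha;\eta)=[1,z,\dots,z^{n-d-1},\,z^{b_1}F(\alpha+z),\dots,z^{b_d}F(\alpha+z)] .
\]
Divided differences are weighted integrals of derivatives, so A2 shows that $\Delta_B$ satisfies (ii).

For $|S|=d$, let $q_S(z)=\prod_{t\notin S}(z-\eta_t)$. Then
\[
f_S=\pm[1,\dots,z^{n-d-1},\,q_S(z)F(\alpha+z),\dots,z^{d-1}q_S(z)F(\alpha+z)] .
\]
Indeed, the last $d$ columns vanish in the rows outside $S$, so the determinant factors. Up to sign, it is $f_S\prod_{t\in S}q_S(\eta_t)$ times the Vandermonde determinants of $S$ and its complement.

The polynomial $z^iq_S(z)$, for $i<d$, has degree at most $n-1$. Its coefficient of $z^b$ is homogeneous in $\eta$ of degree $n-d+i-b$. Expanding the last $d$ columns thus gives $f=\sum_Bg_B\Delta_B$, where the degree of $g_B$ depends only on $B$. This is (i).

At $\eta=0$, divided differences become Taylor coefficients. Write $c_k=F^{(k)}(\alpha)/k!$, with $c_k=0$ for $k<0$. Setting $\lambda_l=n-d-1+l-b_l$, the $2^n$ functions $\Delta_B(\alpha;0)$ are
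\begin{equation}\label{schur}
s_\lambda=\det(c_{\lambda_l-l+i})_{l,i=1}^d,\qquad 0\le d\le n,\quad n-d\ge\lambda_1\ge\dots\ge\lambda_d\ge0 .
\end{equation}
Trailing zeros are retained in $\lambda$. For $n<5$, this list is a subset of the list for $n=5$.

\medskip\noindent\emph{Step 2: independence for five tied periods.} For $F=\Phi$, we have $c_0=\Phi$ and
\[
c_1=\varphi,\qquad c_2=-\frac{\alpha}{2}\varphi,\qquad c_3=\frac{\alpha^2-1}{6}\varphi,\qquad c_4=-\frac{\alpha^3-3\alpha}{24}\varphi .
\]
Define
\begin{gather*}
e_0=c_1^2=\varphi^2,\qquad e_1=c_1c_2=-\frac{\alpha}{2}\varphi^2,\qquad e_2=c_2^2-c_1c_3=\frac{\alpha^2+2}{12}\varphi^2,\\
e_3=c_2c_3-c_1c_4=-\frac{\alpha^3+\alpha}{24}\varphi^2,\qquad e_4=c_3^2-c_2c_4=\frac{\alpha^4+\alpha^2+4}{144}\varphi^2 .
\end{gather*}
Regard $\alpha,\varphi,\Phi$ as indeterminates. The ten polynomials $1,c_1,\dots,c_4,e_0,\dots,e_4$ are linearly independent, since they have different pairs of degrees in $(\varphi,\alpha)$.

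The following table lists 32 combinations of the 32 determinants \eqref{schur} for $n=5$. Beside them, in the same order and up to sign, are their terms of highest degree in $c_0$.
\[
\begin{array}{c|l|l}
d&\text{combinations}&\text{highest terms}\\\hline
0&1&1\\
1&s_0,\ s_1,\ s_2,\ s_3,\ s_4&c_0,\ c_1,\dots,c_4\\
2&s_{00},\ s_{10},\ s_{20},\ s_{30},\ s_{31}&c_0^2,\ c_0c_1,\dots,c_0c_4\\
2&s_{11}+s_{20},\ s_{21}+s_{30},\ s_{22},\ s_{32},\ s_{33}&e_0,\dots,e_4\\
3&s_{000},\ s_{100},\ s_{200},\ s_{210},\ s_{211}&c_0^3,\ c_0^2c_1,\dots,c_0^2c_4\\
3&s_{110}+s_{200},\ s_{111}+s_{210},\ s_{220},\ s_{221},\ s_{222}&c_0e_0,\dots,c_0e_4\\
4&s_{0000},\ s_{1000},\ s_{1100},\ s_{1110},\ s_{1111}&c_0^4,\ c_0^3c_1,\dots,c_0^3c_4\\
5&s_{00000}&c_0^5
\end{array}
\]
To check the entries, note that $s_{ab}=c_ac_b-c_{a+1}c_{b-1}$ and that appending a zero to $\lambda$ multiplies $s_\lambda$ by $c_0$. The remaining determinants are as follows, with dots for lower powers of $c_0$:
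\begin{gather*}
s_{111}=c_0^2c_3-2c_0c_1c_2+c_1^3,\qquad s_{211}=c_0^2c_4+\cdots,\qquad s_{221}=-c_0e_3+c_1e_2,\\
s_{222}=c_0e_4+\cdots,\qquad s_{1111}=-c_0^3c_4+\cdots.
\end{gather*}
For each power of $c_0$, the coefficients in the last column are distinct members of the ten independent polynomials. In a nontrivial linear combination, the highest power of $c_0$ therefore cannot cancel. The determinants \eqref{schur} are thus linearly independent polynomials in $(\alpha,\varphi,\Phi)$ for every $n\le5$.

\medskip\noindent\emph{Step 3: arbitrary ties.} Group the periods by the distinct values $a_1,\dots,a_r$ of $\eta^0$, in decreasing order of group size. In each group choose a period $t_0$, and apply Step 1 with $\alpha+\eta_{t_0}$ in place of $\alpha$ and $\eta_t-\eta_{t_0}$ in place of $\eta_t$. The vector $f$ is the tensor product of the corresponding vectors for the groups. This gives a decomposition \eqref{decomp} satisfying (i) and (ii). At $\eta^0$, its functions $b_k$ are the products formed by taking one determinant \eqref{schur} from each group, evaluated at $\alpha+a_i$.

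A group of size one contributes $1,\Phi$. A group of size two contributes $1,\Phi,\varphi,\Phi^2$. Since $T\le5$, only the first group can have size three or more, and only the first two can have size two or more. Hence the first group involves only $\alpha,\varphi(\alpha+a_1),\Phi(\alpha+a_1)$. The second involves only $\varphi(\alpha+a_2),\Phi(\alpha+a_2)$, and each later group involves only $\Phi(\alpha+a_i)$.

These sets of functions are disjoint and, by Lemma \ref{indep}, jointly algebraically independent. Products of linearly independent families of polynomials in disjoint sets of indeterminates are linearly independent. This proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{p5}}

By A2 through A4, the probabilities $\Pr[Y=y\mid X]$ are bounded away from zero, and $\dot\ell$ is bounded.

\begin{proof}[Proof of part (a)]
Let $L_y(\alpha;x)=\Pr[Y=y\mid X=x,\alpha]$. These $2^T$ functions span the same space as the $f_S(\cdot\,;x\beta)$. The vector $X\beta$ has a density. By Proposition \ref{p1} and A4, the $L_y(\cdot\,;x)$ are therefore independent in $L^2(\pi_x)$ for almost every $x$. Inverting their Gram matrix gives $h(\alpha,x)=\sum_yu_y(x)L_y(\alpha;x)$ with
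\[
\int hL_y\,d\pi_x=\Pr[Y=y\mid X=x]\,b'\dot\ell(x,y)\qquad\text{for all }y .
\]
That is, $\E[h\mid X,Y]=b'\dot\ell$, which also implies $\E[h\mid X]=0$. The bounded functions $h\,1\{|u(X)|\le C\}$ give
\[
I(b)\le\E\big[(b'\dot\ell)^2\,1\{|u(X)|>C\}\big],
\]
and the right side tends to zero as $C\to\infty$.
\end{proof}

For part (b), we first show that some restriction responds to the length of $\beta$. Let $m$ be the least $T$ with $\det\Gamma_T\equiv0$. Let $\mathcal N$ be the set of real analytic maps $v:\R^m\to\R^{2^m}$ with $v(\eta)\cdot f(\alpha;\eta)\equiv0$. It has a nonzero element, because $\Gamma_m$ is singular over the integral domain of analytic functions. Put $\mathcal E=\sum_t\eta_t\,\partial/\partial\eta_t$.

\begin{lem}\label{euler}
If $F$ is quasi-abelian, there is a $v\in\mathcal N$ with $(\mathcal Ev)\cdot f\not\equiv0$.
\end{lem}

\begin{proof}
Suppose instead that $\mathcal E\mathcal N\subseteq\mathcal N$. The product rule and induction give $v\cdot\mathcal E^jf\equiv0$ for all $v\in\mathcal N$ and $j\geq0$. By analyticity,
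\begin{equation}\label{ray}
v(\eta)\cdot f(\alpha;c\eta)=0\qquad\text{for all }c>0 .
\end{equation}

Being quasi-abelian, $F$ is meromorphic on $\C$. We use these standard facts about the Nevanlinna characteristic $\mathcal T(r,g)$ \cite{hayman}. It increases with $r$. Up to bounded terms, it is subadditive over sums and products, and is unchanged by taking reciprocals. The order of $g$, namely $\limsup\log^+\mathcal T(r,g)/\log r$, is invariant under translation. A nonconstant function that takes one value at least $Cr$ times in $|z|\le r$, for some $C>0$ and all large $r$, has order at least one.

Fix a nonzero $v\in\mathcal N$. Choose $\eta$ with $v(\eta)\neq0$, with $\det\Gamma_{m-1}(\eta_1,\dots,\eta_{m-1})\neq0$, with $|\eta_t|\le1$ for $t<m$, and with $\eta_m>1$ as large as we wish. This is possible because the first two conditions hold on a dense open set. At $c=1$, the coefficient of $F(\alpha+c\eta_m)$ in \eqref{ray} is not identically zero in $\alpha$, by the condition on $\Gamma_{m-1}$. Choose $\alpha_0$ at which it is nonzero, and put $g(z)=F(\alpha_0+z)$.

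Equation \eqref{ray} extends to complex $c$. It expresses $g(\eta_mc)$ as a ratio of polynomials of degree at most one in each of $g(\eta_1c),\dots,g(\eta_{m-1}c)$. Thus
\[
\mathcal T(\eta_mr,g)\le C_m\mathcal T(r,g)+O(1),
\]
where $C_m>1$ depends only on $m$. The order of $F$ is then at most $\log C_m/\log\eta_m$, and so it is zero.

Now use the group $G$ constructed in Section \ref{s1}. Its function field $K$ is generated by translates of $F$, so every element of $K$ has order zero. By Chevalley's theorem and the structure of commutative linear groups \cite{milne}, either $G$ has a nonzero abelian variety as a quotient, or $G\cong\C^s\times(\C^*)^k$.

In the first case, take a nonconstant rational function $u$ on the quotient, and let $\bar\gamma$ be the image of $\gamma$ there. Then $u\circ\bar\gamma\in K$ is nonconstant. Choose a small closed disc $D$ such that $u$ is regular on $\bar\gamma(D)$ and the value of $u\circ\bar\gamma$ at the center is not taken on the boundary. The quotient is a compact group, so the real $t$ for which $\bar\gamma(t)$ lies in a given neighborhood of the identity have bounded gaps. If that neighborhood is small, Rouch\'e's theorem shows that the same value is taken in each such disc $D+t$. So $u\circ\bar\gamma$ has order at least one, a contradiction.

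In the second case, $k\ge1$ would put a nonconstant exponential, of order one, in $K$. Hence $G=\C^s$ and $F$ is a rational function. This is also impossible, because $F$ has different finite limits at $\pm\infty$.
\end{proof}

\begin{proof}[Proof of part (b)]
Take $T_1=2m$ and $v$ from Lemma \ref{euler}, and fix $b\ne0$. For an $m\times p$ matrix $x$, let
\[
\rho(\alpha;x)=\frac{d}{ds}\Big|_{s=0}v\big(x(\beta+sb)\big)\cdot f(\alpha;x\beta).
\]
If $b$ is a multiple of $\beta$, this is a nonzero multiple of $(\mathcal Ev)\cdot f$ at $\eta=x\beta$. Otherwise, for any $\eta$ we can choose $x$ with $x\beta=xb=\eta$, and then $\rho=(\mathcal Ev)\cdot f$. In both cases $\rho\not\equiv0$. By analyticity, there is an $x^*$, with rows arbitrarily close to $x^0$, such that $\rho(\cdot\,;x^*)\not\equiv0$.

Let $A=\{1,\dots,m\}$ and $B=\{m+1,\dots,2m\}$. Consider the design matrix with $X_A=X_B=x^*$ and all other rows equal to $x^0$. The map $x\mapsto\rho(\cdot\,;x)$ is continuous in the supremum norm. By A4 and A5, this matrix has a neighborhood $U$ of positive probability on which, almost surely,
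\[
\int\rho(\alpha;X_A)\rho(\alpha;X_B)\,d\pi_X\ \ge\ \frac\kappa2\int_J\rho(\alpha;x^*)^2\,d\alpha>0 .
\]
Define $\psi^A_s=\sum_{S\subseteq A}v_S(X_A(\beta+sb))\,Y_S$, and define $\psi_s^B$ in the same way from the periods in $B$. Using a dot for the derivative at $s=0$, put $Z=1_U(X)\dot\psi^B$. Conditional independence gives
\begin{equation}\label{slope}
\E[\dot\psi^AZ]=\E\Big[1_U(X)\int\rho(\alpha;X_A)\rho(\alpha;X_B)\,d\pi_X\Big]>0 .
\end{equation}

Under the coefficient $\beta+sb$, the product $\psi_s^AZ$ has mean zero given $(X,\alpha)$. At $s=0$, this shows that $\psi_0^AZ$ is orthogonal to every $\E[h\mid X,Y]$. Differentiating in $s$ shows that $\E[\psi_0^AZ\,b'\dot\ell]=-\E[\dot\psi^AZ]$. The Cauchy--Schwarz inequality now gives
\[
I(b)\ge\frac{\E[\dot\psi^AZ]^2}{\E[(\psi_0^AZ)^2]}>0 .
\]

Finally, suppose that $F$ were not scale-detecting. Take a small $\beta\neq0$ and $b=\beta$. By Proposition \ref{p3}(b), $(1+s)\beta$ would be compatible with the data for all small $s$. Then $\E[\psi^A_sZ]=0$ for all small $s$, contradicting \eqref{slope}.
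\end{proof}

\subsection{Verification of the examples}\label{examples}

The examples in the first row of Table \ref{tab} are rational functions of finitely many exponentials. For these, take $G$ to be the Zariski closure of $x\mapsto(e^{\lambda_1x},\dots,e^{\lambda_kx})$ in $(\C^*)^k$. The normal distribution is covered by \eqref{normal} and Proposition \ref{p4}(c).

The extreme value distribution $F(x)=\exp(-e^{-x})$ satisfies $(F')^2-FF''=FF'$. The two sides are nonzero and have different weights, so $F$ is scale-detecting. The functions $f_S=\exp(-e^{-\alpha}\sum_{t\in S}e^{-\eta_t})$ are independent whenever the subset sums are distinct, so $F$ is not quasi-abelian.

For the Student distribution with $\nu$ degrees of freedom, $L=F''/F'=-(\nu+1)x/(\nu+x^2)$ is rational. So $L$ and $L'$ satisfy a nonzero polynomial relation, which gives a polynomial differential equation for $F$ after clearing denominators. The ratio $L'/L^2$ is not constant, so the set $\{(cL(x),c^2L'(x)):c>0,\ x\in\R\}$ has interior points. The relation cannot hold on all of this set, and $F$ is scale-detecting. At $i\sqrt\nu$, the density has a branch point unless $\nu$ is an odd integer. In that case it has a pole with nonzero residue, since it integrates to one. Either way $F$ is not meromorphic on $\C$, and so it is not quasi-abelian.

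For the last row, let $F=H/(1+H)$ with $H(x)=\sum_{j\geq1}2^{-j}e^{\lambda_jx}$, where the $\lambda_j\in[1,2]$ are linearly independent over $\mathbb Q$. Condition A2 holds because $\operatorname{Re}H>0$ when $|\operatorname{Im}x|<\pi/4$. If $F$ satisfied a nontrivial autonomous polynomial differential equation, so would $H$, say $P(H,\dots,H^{(m)})=0$ with $P$ of degree $d\geq1$. The left side is an absolutely convergent sum of exponentials with bounded exponents, so all its coefficients must vanish. For distinct $j_1,\dots,j_d$, consider the coefficient of $e^{(\lambda_{j_1}+\dots+\lambda_{j_d})x}$. It is a nonzero multiple of the polarization of the degree-$d$ part of $P$, evaluated at the vectors $(1,\lambda_{j_i},\dots,\lambda_{j_i}^m)$. This polarization is a nonzero polynomial in $\lambda_{j_1},\dots,\lambda_{j_d}$, and cannot vanish on a product of $d$ disjoint infinite sets. Hence no such equation exists, and $F$ is not scale-detecting.

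\end{document}
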